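\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\Lt}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ob}{Ob}

\begin{document}

\title{Stable invariants and the Russian conjecture\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a representation of a connected reductive group $G$ over an algebraically closed field of characteristic $p>0$. The Russian conjecture, recently proved in characteristic zero, is false for such representations. We prove a form of it which holds for every $p$. Divide $\OO(V)$ by its invariants of positive degree, and repeat until none are left. We show that $V$ is equidimensional if and only if the resulting algebra is a complete intersection. Cofreeness of an equidimensional $V$ is equivalent to the vanishing of an obstruction built from the higher cohomology of $G$ in $\OO(V)$. In particular the conjecture holds in its original form whenever $\OO(V)$ has a good filtration, and it holds over the integers when this is so at every prime. The main tool is a truncation theorem for equivariant complexes, proved by estimating weights in perfect closures.
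\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $K$ of characteristic $p\geq0$. Let $X=\Spec S$ be a smooth {\it conical} $G$-variety. This means that $S$ is a polynomial ring in $n$ variables of positive degrees, on which $G$ acts rationally by graded automorphisms. The main case is that of a finite dimensional representation $X=V$. Put $R=S^G$ and $d=\dim R$. The ideal $R_+S$ is the {\it Hilbert ideal}, and its zero set $\NN$ is the {\it null cone}. The action $(X,G)$ is {\it equidimensional} if all fibers of $X\to\Spec R$ have dimension $n-d$, or equivalently if $\NN$ has codimension $d$. It is {\it cofree} if $S$ is a free $R$-module. A cofree action is equidimensional, and its ring of invariants is polynomial. For $p=0$, Popov \cite{Po} and Kac \cite{Ka} predicted the converse.

\medskip
\noindent{\bf The Russian conjecture} {\it Every equidimensional representation of a connected group is cofree.}
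\medskip

\noindent Wehlau \cite{W} proved this for tori, and Nakajima \cite{N1} extended his theorem to stable torus actions on factorial conical varieties. On normal conical varieties the statement fails. Nakajima \cite{N2} repaired it there by isolating a finite obstruction to cofreeness. The conjecture itself has now been proved by Liu \cite{Liu}. He deduces it from a theorem, found independently by Xu \cite{Xu}: a normal variety has quotient singularities if it has a finite smooth cover of degree invertible in $K$. This method also gives information for $p>0$ (cf.\ Theorem 4.5 of \cite{Liu}). However, both proofs of the covering theorem divide a trace by the degree of the cover.

For $p>0$ the conjecture is false, already for the adjoint representation of $F_4$ in characteristic $3$ (cf.\ Example \ref{F4}). In the spirit of \cite{N2}, we therefore study the following problem.

\begin{prob}\label{problem}
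Suppose that $p>0$ and that $(X,G)$ is equidimensional.
\begin{itemize}
\item Is there a form of cofreeness which always holds, and which characterizes equidimensionality?
\item What is the obstruction to cofreeness itself? Does it vanish when $S$ has a good filtration?
\end{itemize}
\end{prob}

For $p>0$ the algebra $S/R_+S$ can have invariants which do not come from $R$. So we iterate. Put $J_0=0$, and let $J_{m+1}/J_m$ be the ideal of $S/J_m$ generated by its homogeneous invariants of positive degree. The union
\[J=\bigcup_m J_m\]
is the {\it ideal of stable invariants}. It is the smallest $G$-stable graded ideal with $(S/J)^G=K$. For finite groups this construction is due to Kac and Peterson \cite{KP} (see also \cite{NNS}). They proved that the closely related ideals of generalized invariants of reflection groups are complete intersections.

Sect.\ 3 and 4 contain the main work. In Sect.\ 3 we show that the higher cohomology of $G$ is almost zero in the perfect closure of a suitable finite extension of $S$. In Sect.\ 4 we consider the equivariant complexes of $S$-modules on whose derived fiber at the origin $G$ acts trivially. Theorem \ref{truncation} says that, for an equidimensional action, this class of complexes is closed under taking cohomology modules. It is proved by comparing weights with degrees, and no trace is used. In Sect.\ 5 we deduce the answer to the first question.

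\begin{thm}\label{main}
Suppose that $p>0$. Then $(X,G)$ is equidimensional if and only if $J$ is generated by a homogeneous regular sequence. In this case, with $H=S/J$:
\begin{itemize}
\item[(i)] $J=(a_1,\dots,a_d)$, where each $a_i$ is homogeneous and is $G$-invariant modulo $(a_1,\dots,a_{i-1})$.
\item[(ii)] The $J$-adic filtration of $S$ has a $G$-stable refinement whose quotients are shifts of $H$, one for each monomial in $a_1,\dots,a_d$.
\item[(iii)] $S/R_+S$ has a finite $G$-stable filtration whose quotients are shifts of $H$. In particular it is Cohen--Macaulay.
\end{itemize}
\end{thm}

For $p=0$ we have $J=R_+S$, and this ideal is a complete intersection exactly when the action is cofree. So the equivalence in Theorem \ref{main}, read in characteristic zero, is the Russian conjecture for reductive groups. Assertion (ii) is the separation of variables $S\cong K[a_1,\dots,a_d]\otimes H$, up to a filtration.

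For the second question we define a vector space $\Ob(X,G)$ in Definition \ref{obstruction}. It is built from subquotients of the spaces $\Tor^R_{i+1}(K,H^i(G,S))$, $i>0$.

\begin{cor}\label{cofree}
Suppose that $p>0$ and that $(X,G)$ is equidimensional. Then $(X,G)$ is cofree if and only if $\Ob(X,G)=0$. It is cofree in each of the following cases:
\begin{itemize}
\item[(a)] $(S/R_+S)^G=K$;
\item[(b)] $H^i(G,S)=0$ for $0<i<d$;
\item[(c)] $S$ has a good filtration.
\end{itemize}
\end{cor}

Equidimensionality is preserved by reduction modulo every prime (cf.\ Lemma \ref{reduction}). Hence Theorem \ref{main} applies, in every characteristic, to every lattice in a cofree complex representation, for instance to all those in the tables of \cite{Sch,Lit}. Corollary \ref{integral} gives cofreeness over $\Z$ under the hypothesis (c) at all primes.

The idea of showing that a group acts trivially on the generators of a Tor module goes back to Serre \cite{Se} and is central in \cite{Liu}. Flatness of the Frobenius map is central in \cite{Xu}. Our use of the roots $c^{1/q}$ of one fixed element is modeled on tight closure \cite{HH}, and the final passage through the conormal module $J/J^2$ follows the theory of generalized invariants \cite{KP,NNS}.

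From now on $p>0$, and $q$ denotes a power of $p$. We fix a maximal torus $T$ of $G$, and {\it weight} means $T$-weight. For a graded ring $A$, let $A_+$ be its part of positive degree. For a domain $A$, let $\mathcal Q(A)$ be its field of fractions and $A_\infty=\bigcup_qA^{1/q}$ its perfect closure. Complexes are indexed cohomologically, and $\tau^{\leq j}$, $\tau^{>j}$ are the canonical truncations.

\section{Preliminaries}

We use four known results. In the first three, $L$ is an algebraically closed field and $O$ is a finitely generated commutative $L$-algebra on which a connected reductive $L$-group $G$ acts rationally.

\begin{itemize}
\item[(F1)] {\it Geometric reductivity} (Appendix to Chap.\ 1 of \cite{MFK}). The algebra $O^G$ is finitely generated, and $M^G$ is finite over $O^G$ for every finite equivariant $O$-module $M$. The map $\Spec O\to\Spec O^G$ is surjective, and each closed fiber contains exactly one closed orbit. For a $G$-stable ideal $I$, every element of $(O/I)^G$ has a power in the image of $O^G$.

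\item[(F2)] {\it Finite generation of cohomology} \cite{TvdK}. The $L$-algebra $H^*(G,O)$ is finitely generated. Hence it is noetherian, and each $H^i(G,O)$ is finite over $O^G$.

\item[(F3)] {\it Coherent completeness} (the case of artinian invariants in \cite{AHL}). Suppose that $O^G=L$, and let $I$ be the ideal of the unique closed orbit. Then $M\mapsto(M/I^mM)_m$ is an equivalence from finite equivariant $O$-modules to compatible systems of finite equivariant $O/I^m$-modules.

\item[(F4)] {\it The Ferrand--Vasconcelos theorem} (Theorem 2.2.8 of \cite{BH}). Let $I$ be a proper ideal of a regular local ring $Q$. If $I/I^2$ is free over $Q/I$, then $I$ is generated by a regular sequence.
\end{itemize}

The conjugates of $T$ generate $G$. So a rational $G$-module whose only weight is zero is trivial. In particular an extension of trivial $G$-modules is trivial.

\begin{lem}\label{easy}
Let $a_1,\dots,a_r$ be minimal homogeneous generators of $J$, in order of increasing degree.
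\begin{itemize}
\item[(i)] Each $a_i$ is invariant modulo the ideal generated by the $a_j$ of smaller degree.
\item[(ii)] The zero set of $J$ is $\NN$, and $r\geq d$.
\item[(iii)] If $J$ is generated by a homogeneous regular sequence, then $(X,G)$ is equidimensional.
\end{itemize}
\end{lem}

\begin{proof}
{\it (i):} By construction $J/S_+J$ is an iterated extension of trivial modules, so it is trivial. Thus $ga_i-a_i\in S_+J$ for $g\in G$.

{\it (ii):} By (i) and (F1) there are homogeneous $f_i\in R_+$ such that $f_i$ is congruent to a power of $a_i$ modulo $(a_1,\dots,a_{i-1})$. Then $J$ and $(f_1,\dots,f_r)S$ have the same zero set. As $(f_1,\dots,f_r)S\subseteq R_+S\subseteq J$, this set is $\NN$. The quotient map is surjective, so the $f_i$ generate an $R_+$-primary ideal of $R$. Hence $r\geq d$.

{\it (iii):} In this case $\NN$ has codimension $r\geq d$. Its codimension is at most $d$, because it is the zero set of a homogeneous system of parameters of $R$.
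\end{proof}

\section{Perfect closures with group actions}

For a commutative $G$-algebra $A$, the cohomology $H^*(G,A)$ is computed by the Hochschild complex, with terms $C^i(G,A)=K[G^i]\otimes_KA$ (cf.\ I.4.16 of \cite{Ja}). This is the complex of a cosimplicial ring. So the $p$-th power map induces an additive endomorphism $F$ of $H^i(G,A)$.

If $A$ is a domain, the perfect closure of this cosimplicial ring is the Hochschild complex of the affine group scheme $G_\infty=\Spec K[G]_\infty$ acting on $A_\infty$. Therefore
\begin{equation}\label{limit}
H^i(G_\infty,A_\infty)=\varinjlim\bigl(H^i(G,A)\xrightarrow{F}H^i(G,A)\xrightarrow{F}\cdots\bigr).
\end{equation}
This is a module over $H^0(G_\infty,A_\infty)=(A^G)_\infty$. For $c\in A^G$, the element $c^{1/p^e}$ acts on the $e$-th term of the system as $c$ does.

In the next two lemmas $L$ is an algebraically closed extension of $K$, and $O$ is a finitely generated $L$-algebra with a rational action of $G_L$. We write $G$ for $G_L$.

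\begin{lem}\label{nilpotent}
Suppose that $O^G$ is finite dimensional and that all closed orbits in $\Spec O$ have connected stabilizers. Then, for $i>0$, every element of $H^i(G,O)$ is killed by a power of $F$.
\end{lem}

\begin{proof}
By (F1) there are finitely many closed orbits. Let $I$ be the ideal of their union. Let $G/P$ be one of them, where $P$ is the scheme-theoretic stabilizer. Since $G/P$ is affine, restriction to $P$ and evaluation at the base point give an isomorphism
\[H^i(G,L[G/P])\cong H^i(P,L)\]
(cf.\ I.4.6 and I.5.13 of \cite{Ja}), which commutes with $F$. A high power of the Frobenius map of $L[P]$ factors through $L[P_{\rm red}]$. So a power of $F$ on $H^i(P,L)$ factors through $H^i(P_{\rm red},L)$. The variety $G/P_{\rm red}$ is finite over $G/P$, hence affine, and so the connected group $P_{\rm red}$ is reductive \cite{Ri}. Thus $H^i(P_{\rm red},L)=0$ (cf.\ II.4.11 of \cite{Ja}). It follows that $F$ is nilpotent on $H^i(G,O/I)$.

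It remains to treat classes coming from $H^i(G,I)$. An invariant in $I$ vanishes on all closed orbits, so it is nilpotent. Hence the invariants of the Rees algebra $\bigoplus_{m\geq0}I^m$ are generated over $O^G$ by finitely many nilpotent elements, and form a finite dimensional algebra. By (F2), $\bigoplus_mH^i(G,I^m)$ is finite dimensional. Thus $H^i(G,I^m)=0$ for large $m$. Since $F^e$ carries the image of $H^i(G,I)$ into the image of $H^i(G,I^{p^e})$, the assertion follows.
\end{proof}

\begin{lem}\label{cover}
Suppose that $O^G=L$. Then there is a finite surjective equivariant morphism $\Spec O'\to\Spec O$ such that all closed orbits in $\Spec O'$ have connected stabilizers.
\end{lem}

\begin{proof}
Let $\Spec O/I=G/P$ be the closed orbit. The covering $G/P^0\to G/P$ is finite \'etale. Finite \'etale coverings and their morphisms lift uniquely along nilpotent thickenings. So this covering lifts, with its $G$-action, to every $\Spec O/I^m$. The equivalence (F3) respects tensor products. Hence the lifts come from a finite equivariant $O$-algebra $O'$.

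Each $O'/I^mO'$ is locally free of rank $|P/P^0|$ over $O/I^m$. So $O'$ is locally free of this rank along the closed orbit. The locus where this holds is open and $G$-stable, and therefore it is all of $\Spec O$. This gives surjectivity. A closed orbit in $\Spec O'$ lies over $G/P$, so it equals $G/P^0$.
\end{proof}

\begin{pr}\label{almost}
There are a graded $G$-domain $A\supseteq S$, finite over $S$, and a nonzero homogeneous $c_0\in R$ such that
\[c_0^{1/q}\cdot H^i(G_\infty,A_\infty)=0\qquad\text{for all $i>0$ and all $q$}.\]
\end{pr}

\begin{proof}
If $R=K$, the origin is the only closed orbit. By Lemma \ref{nilpotent} we can take $A=S$ and $c_0=1$.

Suppose that $R\neq K$. Inverting the nonzero homogeneous elements of $R$ gives a ring $R'=K_0[u^{\pm1}]$, where $K_0$ is a field and $m=\deg u>0$. Let $L$ be an algebraic closure of $K_0$, and put $\overline R=L[t^{\pm1}]$, where $t^m=u$ and $\deg t=1$. This ring is free and integral over $R'$. For a graded $R$-module $M$, let $M_L$ be the degree zero part of $M\otimes_R\overline R$. Then
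\[M\otimes_R\overline R=M_L[t^{\pm1}],\qquad M_L\cong M\otimes_R\overline R/(t-1).\]
The functor $M\mapsto M_L$ is exact, so it commutes with $G$-cohomology. A homogeneous element of $M$ maps to zero in $M_L$ only if it is killed by a nonzero homogeneous element of $R$.

We have $(S_L)^G=L$. Apply Lemma \ref{cover} to $O=S_L$. The graded ring $O'[t^{\pm1}]$ is integral over $S\otimes_RR'$, and it has a minimal prime lying over the zero ideal of $S$. This prime is graded and $G$-stable. Let $D$ be the quotient by it. Choose a finite dimensional graded $G$-submodule $W\subseteq D$ which generates $D$ over $S\otimes_R\overline R$. After multiplying $W$ by a nonzero homogeneous element of $R$, we may suppose that its elements are integral over $S$. Put $A=S[W]$.

The surjection $A\otimes_R\overline R\to D$ is injective on $A$, so its kernel is a minimal prime. The minimal primes of $A\otimes_R\overline R$ correspond to the primes of $\mathcal Q(A)\otimes_{K_0(u)}L(t)$. They are permuted transitively by the automorphisms of the normal extension $L(t)/K_0(u)$. These automorphisms preserve $\overline R$ and its grading, and they commute with the $K$-group $G$. Hence each irreducible component of $\Spec A_L$ is equivariantly isomorphic, over a $K$-automorphism of $L$, to a closed subvariety of $\Spec O'$. So all closed orbits in $\Spec A_L$ have connected stabilizers. Also $(A_L)^G$ is finite over $(S_L)^G=L$.

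Thus Lemma \ref{nilpotent} applies to $A_L$. It shows that, for $i>0$, a power of $F$ sends any element of $H^i(G,A)$ to an $R$-torsion class. The $R$-torsion classes form a graded $F$-stable ideal of the noetherian ring $H^*(G,A)$. So they are all killed by one nonzero homogeneous $c_0\in R$. By (\ref{limit}), each element of $H^i(G_\infty,A_\infty)$ is killed by $c_0^{1/q}$ for all large $q$, and hence for all $q$.
\end{proof}

A graded domain which is finite over $S$ has no elements of negative degree, and its degree zero part is $K$. This applies to $A$.

\section{Equivariant complexes of weight zero}

By a {\it $(G,S)$-module} we mean a finitely generated graded $S$-module with a compatible rational action of $G$ preserving degrees. Let $\DD$ be the bounded derived category of these modules. Every $(G,S)$-module is a quotient of some $S\otimes_KW$ with $\dim W<\infty$, and $S$ is regular. So every object of $\DD$ is represented by a bounded complex of $(G,S)$-modules which are free over $S$.

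\begin{df}
An object $C$ of $\DD$ has {\it weight zero} if $G$ acts trivially on $H^*(C\Lt_SK)$. We denote the dimension of this space by $b(C)$.
\end{df}

Thus a module $M$ has weight zero if $G$ acts trivially on all $\Tor^S_i(M,K)$. Its lowest nonzero homogeneous component then consists of invariants, since it embeds in $M/S_+M$. Objects of weight zero are closed under shifts, cones and $\Lt_S$.

\begin{lem}\label{bottom}
Let $C\neq0$ be an object of $\DD$. Let $t$ be the least degree in which $H^*(C)\neq0$, and let $i$ be the least index with $W=H^i(C)_t\neq0$.
\begin{itemize}
\item[(i)] There is a morphism $S\otimes_KW[-i]\to C$ which is injective on $H^*(-\Lt_SK)$. Its cone $C'$ satisfies $b(C')<b(C)$.
\item[(ii)] If $C$ has weight zero, it is obtained from the modules $S(a)$, $a\in\Z$, by finitely many shifts and cones.
\end{itemize}
\end{lem}

\begin{proof}
{\it (i):} The complex of $G$-modules $\tau^{\leq i}(C_t)$ is a subcomplex of $C_t$ quasi-isomorphic to $W[-i]$. Multiplication $S\otimes_K\tau^{\leq i}(C_t)\to C$ gives the morphism. Now forget $G$, and replace $C$ by a minimal complex of graded free modules. Its differential vanishes in the lowest degree. Hence that degree is $t$, and $H^*(C)_t\to H^*(C\Lt_SK)_t$ is bijective. This proves injectivity, and $b(C')=b(C)-\dim W$.

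{\it (ii):} By (i), $W$ is trivial and $C'$ has weight zero. Use induction on $b(C)$.
\end{proof}

The next proposition is the one place where equidimensionality is used in this section.

\begin{pr}\label{key}
Suppose that $(X,G)$ is equidimensional. If $C\in\DD$ has weight zero and $M=H^j(C)$, then $G$ acts trivially on $M/S_+M$.
\end{pr}

\begin{proof}
Take $A$ and $c_0$ as in Proposition \ref{almost}, and put $B=A^G$. The ring $B$ is finite over $R$.

{\it Step 1: almost flatness.} Since $\dim\NN=n-d$, there are homogeneous $z_1,\dots,z_{n-d}\in S_+$ such that $S$ is finite over $R[z]=R[z_1,\dots,z_{n-d}]$. Then $A$ is finite over $B[z]$. Counting transcendence degrees, we see that $B[z]$ is a polynomial ring over $B$.

A finite graded module over a graded domain contains a graded free submodule of the same rank. So there is a nonzero homogeneous $c_1\in B[z]$ such that multiplication by $c_1$ on $A$ factors through a free $B[z]$-module, which is also $B$-free. Likewise, multiplication by some nonzero homogeneous $c_2\in S$ on $A$ factors through a free $S$-module.

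Put $c=c_0c_1c_2$. Call an $A_\infty$-module {\it almost zero} if it is killed by $c^{1/q}$ for every $q$. Such modules are closed under subquotients, extensions and direct limits. For any $B_\infty$-module $N$, any $S$-module $N'$ and $i>0$,
\begin{equation}\label{tor}
\Tor_i^{B_\infty}(N,A_\infty)\ \text{ and }\ \Tor_i^S(N',A_\infty)\ \text{ are almost zero}.
\end{equation}
Indeed, the first is the direct limit of the modules $\Tor_i^{B^{1/q}}(N,A^{1/q})$, which are killed by $c_1^{1/q}$. Since $S^{1/q}$ is free over $S$, the second is the direct limit of the modules $\Tor_i^{S^{1/q}}(N'\otimes_SS^{1/q},A^{1/q})$, which are killed by $c_2^{1/q}$.

{\it Step 2: invariants almost generate.} Represent $C$ by a bounded complex of $S$-free $(G,S)$-modules, and put $C_\infty=C\otimes_SA_\infty$. This is a complex of $G_\infty$-modules. Let $\Gamma(C)$ be its total Hochschild complex, a complex of $B_\infty$-modules. Projection to the cochains of degree zero is a $B_\infty$-linear chain map $\Gamma(C)\to C_\infty$. It induces a natural transformation of exact functors on $\DD$,
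\[\mu_C:\Gamma(C)\Lt_{B_\infty}A_\infty\longrightarrow C_\infty .\]

We claim that the cone of $\mu_C$ has almost zero cohomology. By Lemma \ref{bottom} (ii) it suffices to take $C=S$. Then $H^0(\Gamma(S))=B_\infty$, so the cone is a shift of $(\tau^{>0}\Gamma(S))\Lt_{B_\infty}A_\infty$. The complex $\tau^{>0}\Gamma(S)$ is the direct limit of its bounded truncations, and its cohomology is killed by all $c_0^{1/q}$. This proves the claim.

Next, the cokernel of
\[H^j(\Gamma(C))\otimes_{B_\infty}A_\infty\longrightarrow H^j(\Gamma(C)\Lt_{B_\infty}A_\infty)\]
embeds in $H^j((\tau^{>j}\Gamma(C))\Lt_{B_\infty}A_\infty)$. The latter is a direct limit of finite extensions of subquotients of the modules $\Tor^{B_\infty}_{i-j}(H^i(\Gamma(C)),A_\infty)$, $i>j$. So it is almost zero by (\ref{tor}).

The image of $H^j(\Gamma(C))$ in $H^j(C_\infty)$ consists of $G_\infty$-invariants. We have shown:
\begin{equation}\label{generate}
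H^j(C_\infty)\big/A_\infty\cdot H^j(C_\infty)^{G_\infty}\ \text{ is almost zero}.
\end{equation}
Moreover, by (\ref{tor}), the natural map
\[\varphi:M\otimes_SA_\infty\longrightarrow H^j(C_\infty)\]
has almost zero kernel and cokernel.

{\it Step 3: weights.} Let $\mathfrak X(T)$ be the character group of $T$. The ring $A_\infty$ and the two modules just mentioned are graded by weights in $\mathfrak X(T)[1/p]$, and $\varphi$ preserves weights. The algebra $A$ is generated by finitely many homogeneous weight vectors of positive degree. So there is a norm on $\mathfrak X(T)\otimes\mathbf R$ such that every nonzero homogeneous weight vector $a\in A_\infty$ satisfies
\begin{equation}\label{norm}
\|{\rm weight}(a)\|\leq\deg a .
\end{equation}

Suppose that $M/S_+M$ has a weight $\chi\neq0$. Choose an $S$-linear map $\lambda:M\to K$ which vanishes on all the other weight spaces, and $v\in M$ with $\lambda(v)=1$. Put $\eta=\min(1,\|\chi\|/2)$. Let $\mathfrak a$ be the ideal of $A_\infty$ spanned by the homogeneous elements of degree at least $\eta$. It contains $S_+$, so $\lambda$ extends to an $A_\infty$-linear map
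\[\lambda':M\otimes_SA_\infty\longrightarrow A_\infty/\mathfrak a .\]
This map kills every vector of a weight $\nu$ with $\|\nu\|\leq\eta$. Indeed, the image of such a vector has weight $\nu-\chi$, of norm at least $\eta$, and (\ref{norm}) applies.

Choose $q$ with $3\deg c<q\eta$. By (\ref{generate}),
\[c^{1/q}\varphi(v\otimes1)=\sum_l s_lh_l,\]
where $s_l\in A_\infty$ and the $h_l$ have weight $0$. Write $c^{1/q}h_l=\varphi(h'_l)$. By (\ref{norm}), all weights occurring in $c^{1/q}h_l$ have norm at most $\eta$. Discarding the other components of $h'_l$, we may suppose the same of $h'_l$. Then $\lambda'(h'_l)=0$. Since $c^{1/q}$ kills the kernel of $\varphi$,
\[v\otimes c^{3/q}=\sum_l c^{1/q}s_lh'_l .\]
Applying $\lambda'$ gives $c^{3/q}\in\mathfrak a$. This is impossible, because $c^{3/q}$ is nonzero and homogeneous of degree less than $\eta$.
\end{proof}

\begin{thm}\label{truncation}
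Suppose that $(X,G)$ is equidimensional. If $C\in\DD$ has weight zero, then so have $\tau^{\leq j}C$ and $H^j(C)$ for every $j$.
\end{thm}

\begin{proof}
Fix $j$ and use induction on $b(\tau^{\leq j}C)$. We may suppose that $\tau^{\leq j}C\neq0$. Lemma \ref{bottom} gives a morphism
\[P=S\otimes_KW[-i]\longrightarrow\tau^{\leq j}C,\]
where $i\leq j$ and $W$ is the lowest homogeneous component of $H^i(C)$. By Proposition \ref{key}, $W$ is trivial. So $P$ and the cone $C'$ of $P\to C$ have weight zero.

Let $E$ be the cone of $P\to\tau^{\leq j}C$. It has no cohomology above $j$, and the octahedral axiom gives a triangle $E\to C'\to\tau^{>j}C$. Thus $E\cong\tau^{\leq j}C'$. Since $b(E)<b(\tau^{\leq j}C)$, the complex $E$ has weight zero by induction. Hence so has $\tau^{\leq j}C$.

Finally, $H^j(C)[-j]$ is the cone of $\tau^{\leq j-1}C\to\tau^{\leq j}C$.
\end{proof}

\begin{cor}\label{abelian}
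Suppose that $(X,G)$ is equidimensional. Then the $(G,S)$-modules of weight zero are closed under kernels, cokernels, images and tensor products over $S$.
\end{cor}

\begin{proof}
The kernel and cokernel of a map are the cohomology modules of its cone, and the image is a kernel. A tensor product is $H^0$ of the derived tensor product.
\end{proof}

\section{Equidimensional reductive actions}

Until Lemma \ref{reduction} we suppose that $(X,G)$ is equidimensional. Put $H=S/J$. Each $S/J_{m+1}$ is the cokernel of an equivariant map from a finite sum of shifts of $S/J_m$ to $S/J_m$. By Corollary \ref{abelian}, all the modules $S/J_m$ have weight zero. The chain $(J_m)$ is stationary, so $H$ and $J$ have weight zero too.

\begin{pr}\label{filtration}
Let $M$ be a $(G,S)$-module of weight zero with support in $\NN$. Then $M$ has a finite filtration by $(G,S)$-submodules whose quotients are shifts of $H$.
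\end{pr}

\begin{proof}
By Lemma \ref{easy} (ii), a power of $J$ kills $M$. The modules $J^iM/J^{i+1}M$ have weight zero by Corollary \ref{abelian}. So we may suppose that $JM=0$ and $M\neq0$.

Let $v\neq0$ be a homogeneous element of $M$ of least degree $t$. It is invariant, so it defines an equivariant map $H\to M(t)$. The kernel $I$ has weight zero and lies in $H_+$. If $I\neq0$, its lowest component consists of invariants of positive degree, contrary to $H^G=K$. Thus $Sv\cong H(-t)$. The module $M/Sv$ has weight zero and fewer generators than $M$, so induction applies.
\end{proof}

\begin{thm}\label{ci}
The ideal $J$ is generated by a homogeneous regular sequence of length $d$.
\end{thm}

\begin{proof}
The module $J/J^2=J\otimes_SH$ has weight zero. By Proposition \ref{filtration} it is an iterated extension, as an $H$-module, of free $H$-modules. So it is free. By (F4), the localization of $J$ at $S_+$ is generated by a regular sequence. Hence the number of minimal homogeneous generators of $J$ equals its height, which is $d$ by Lemma \ref{easy} (ii). These generators form a regular sequence.
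\end{proof}

\begin{df}\label{obstruction}
Let $P_\bullet$ be the minimal graded free resolution of $K$ over $R$, with $P_j$ in cohomological degree $-j$. The {\it obstruction space} of $(X,G)$ is
\[\Ob(X,G)=H^{-1}\bigl({\rm Tot}(P_\bullet\otimes_RC^\bullet(G,S))\bigr).\]
\end{df}

Only finitely many $P_j$ contribute to each internal degree. So there are two spectral sequences converging to the cohomology of this total complex. Their second pages have the terms
\begin{equation}\label{ss}
\Tor^R_j(K,H^i(G,S))\qquad\text{and}\qquad H^i(G,\Tor^R_j(K,S))
\end{equation}
in total degree $i-j$. The first shows that $\Ob(X,G)$ is built from subquotients of $\Tor^R_{i+1}(K,H^i(G,S))$, $i>0$. For example, it vanishes if each $H^i(G,S)$ has projective dimension at most $i$ over $R$.

\begin{pr}\label{criterion}
The action $(X,G)$ is cofree if and only if $\Ob(X,G)=0$.
\end{pr}

\begin{proof}
If $S$ is free over $R$, the second spectral sequence of (\ref{ss}) gives $\Ob(X,G)=0$.

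Otherwise $M=\Tor_1^R(K,S)\neq0$. It is a cohomology module of the complex $(P_2\to P_1\to P_0)\otimes_RS$, which has weight zero. By Proposition \ref{key}, its lowest component $M_t$ consists of invariants. In a minimal graded free resolution of $S$ over $R$, the least degrees of the generators strictly increase. So $\Tor_j^R(K,S)_t=0$ for $j\geq2$. The second spectral sequence now gives $\Ob(X,G)_t\cong(M_t)^G=M_t\neq0$.
\end{proof}

\begin{pr}\label{sufficient}
\leavevmode
\begin{itemize}
\item[(i)] If $J=R_+S$, then $(X,G)$ is cofree.
\item[(ii)] If $H^i(G,S)=0$ for $0<i<d$, then $J=R_+S$.
\end{itemize}
\end{pr}

\begin{proof}
{\it (i):} We can choose minimal homogeneous generators $f_1,\dots,f_d$ of $J$ in $R$. They form a regular sequence by Theorem \ref{ci}. Hence $\bigoplus_mJ^m/J^{m+1}$ is a polynomial ring over $H$ in the classes of the $f_i$, and these classes are invariant. Since $H^G=K$, a homogeneous invariant in $J^m$ is congruent modulo $J^{m+1}$ to a polynomial in the $f_i$ of the same degree. In any fixed degree $J^m$ vanishes for large $m$. Therefore $R=K[f_1,\dots,f_d]$, and $S$ is free over this ring.

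{\it (ii):} Let $a_1,\dots,a_d$ be as in Lemma \ref{easy}. Suppose that $l<d$ and that $a_1,\dots,a_l$ have been replaced by invariants without changing any of the ideals $(a_1,\dots,a_k)$. Put $S_{(k)}=S/(a_1,\dots,a_k)$. For $1\leq k\leq l$, the exact sequence
\[0\to S_{(k-1)}(-\deg a_k)\to S_{(k-1)}\to S_{(k)}\to0\]
is equivariant. By induction on $k\leq l$, we get $H^i(G,S_{(k)})=0$ for $0<i<d-k$, and the map $R\to(S_{(k)})^G$ is surjective. The class of $a_{l+1}$ in $S_{(l)}$ is invariant. So $a_{l+1}$ can be replaced by an invariant as well. In the end $J$ is generated by elements of $R_+$.
\end{proof}

In the next two statements $G$ is a split reductive group scheme over $\Z$ with connected fibers, and $V$ is a representation of $G$ on a free $\Z$-module of finite rank. Every complex representation of a connected reductive group is of the form $V_{\CC}$.

\begin{lem}\label{reduction}
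For any algebraically closed field $k$, the action $(V_k,G_k)$ is equidimensional if and only if $(V_{\CC},G_{\CC})$ is.
\end{lem}

\begin{proof}
For a cocharacter $\lambda$ of a split maximal torus, let $V^+_\lambda$ be the sum of its positive weight spaces in $V$. Only finitely many submodules arise in this way. Each is stable under a parabolic subgroup $P_\lambda$. Let $Z_\lambda$ be the image of the proper morphism $G\times^{P_\lambda}V^+_\lambda\to V$. It is irreducible and maps onto $\Spec\Z$, so all its fibers have the same dimension. By the Hilbert--Mumford criterion, the null cone of $V_k$ is the union of the sets $(Z_\lambda)_k$. Its dimension is therefore independent of $k$.

The ring $\OO(V)^G$ is finitely generated, and $\OO(V)^G\otimes k\subseteq\OO(V_k)^{G_k}$ is an integral extension \cite{Ses,FvdK}. The Hilbert series of $\OO(V)^G\otimes k$ does not depend on $k$. So neither does the dimension of the quotient.
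\end{proof}

\begin{cor}\label{integral}
Let $\Lambda=\Z[1/N]$, where $N\geq1$. Suppose that $(V_{\CC},G_{\CC})$ is equidimensional. Suppose also that $\OO(V_k)$ has a good filtration for $k=\overline{\mathbf F}_p$ and every prime $p\nmid N$. Then $\OO(V_\Lambda)^G$ is a polynomial ring over $\Lambda$, and $\OO(V_\Lambda)$ is a free module over it.
\end{cor}

\begin{proof}
Put $\mathcal S=\OO(V_\Lambda)$ and $\mathcal R=\mathcal S^G$. For a module with a good filtration, the higher cohomology vanishes, and the dimension of the invariants is the multiplicity of the trivial Weyl character (cf.\ II.4.13 and II.4.16 of \cite{Ja}). Comparing dimensions in each degree, we get $\mathcal R\otimes k=\OO(V_k)^{G_k}$ for all the fields $k$ in the statement.

By Lemma \ref{reduction} and Proposition \ref{sufficient}, this ring is polynomial and $\mathcal S\otimes k$ is free over it. The Hilbert series of $\mathcal R$ and $\mathcal S$ therefore determine those of $(\mathcal R_+/\mathcal R_+^2)\otimes k$ and $(\mathcal S/\mathcal R_+\mathcal S)\otimes k$, independently of $p$. So $\mathcal R_+/\mathcal R_+^2$ and $\mathcal S/\mathcal R_+\mathcal S$ are free over $\Lambda$. Homogeneous lifts of their bases generate $\mathcal R$ as an algebra and $\mathcal S$ as an $\mathcal R$-module. Comparison of ranks in each degree shows that there are no relations.
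\end{proof}

\begin{exam}
Let $G$ be any product of general and special linear groups over $\Z$. Let $V^*$ be any direct sum of modules of the forms
\[E,\qquad E\otimes E',\qquad \textstyle\bigwedge^2E,\qquad {\rm Sym}^2E,\]
where $E$ and $E'$ are natural modules of the factors or their duals. This includes the representation spaces of all quivers, with either group at each vertex. The symmetric algebra of each summand has a good filtration \cite{ABW,Bo}, and this property is preserved by tensor products (cf.\ II.4.21 of \cite{Ja}). So if $V$ is equidimensional over one algebraically closed field, then it is cofree over every such field and over $\Z$.
\end{exam}

\begin{exam}\label{F4}
Let $p=3$, let $G$ be of type $F_4$, and let $V$ be its Lie algebra. The complex adjoint representation is equidimensional, and hence so is $V$ by Lemma \ref{reduction}. Restriction identifies $R$ with the invariants of the Weyl group on the Lie algebra of $T$ \cite{CR}. Toda \cite{To} showed that this ring is not polynomial. Thus $(V,G)$ is not cofree, $\Ob(V,G)\neq0$ and $J\neq R_+S$. Nevertheless, $J$ is generated by a regular sequence of length $4$. So the iteration in the definition of $J$ cannot be dispensed with by proving that $J=R_+S$.
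\end{exam}

\begin{proof}[Proof of Theorem \ref{main}]
The equivalence follows from Theorem \ref{ci} and Lemma \ref{easy} (iii). Assertion (i) follows from Lemma \ref{easy} (i).

The $H$-module $J^m/J^{m+1}$ is free on the products of $m$ of the $a_i$. Order these monomials by their degree in $S$. By Lemma \ref{easy} (i), each is invariant modulo the $H$-span of the preceding ones. This gives (ii).

Finally, $S/R_+S=S/J_1$ has weight zero and is supported on $\NN$, so Proposition \ref{filtration} applies to it. An iterated extension of shifts of the complete intersection $H$ is Cohen--Macaulay. This gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cofree}]
The criterion is Proposition \ref{criterion}. Condition (a) says that $J=R_+S$, and (c) implies (b). So Proposition \ref{sufficient} applies in all three cases.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABW} K. Akin, D. Buchsbaum, J. Weyman, Schur functors and Schur complexes, Adv. Math. 44 (1982).

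\bibitem{AHL} J. Alper, J. Hall, D. B. Lim, Coherently complete algebraic stacks in positive characteristic, arXiv:2309.01388.

\bibitem{Bo} G. Boffi, On some plethysms, Adv. Math. 89 (1991).

\bibitem{BH} W. Bruns, J. Herzog, Cohen--Macaulay Rings, revised ed., Cambridge Univ. Press, 1998.

\bibitem{CR} P.-E. Chaput, M. Romagny, On the adjoint quotient of Chevalley groups over arbitrary base schemes, J. Inst. Math. Jussieu 9 (2010).

\bibitem{FvdK} V. Franjou, W. van der Kallen, Power reductivity over an arbitrary base, Doc. Math., Extra Vol. Suslin (2010).

\bibitem{HH} M. Hochster, C. Huneke, Tight closure, invariant theory, and the Brian\c con--Skoda theorem, J. Amer. Math. Soc. 3 (1990).

\bibitem{Ja} J. C. Jantzen, Representations of Algebraic Groups, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{Ka} V. G. Kac, Some remarks on nilpotent orbits, J. Algebra 64 (1980).

\bibitem{KP} V. G. Kac, D. H. Peterson, Generalized invariants of groups generated by reflections, in: Geometry Today, Progr. Math. 60, Birkh\"auser, 1985.

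\bibitem{Lit} P. Littelmann, Koregul\"are und \"aquidimensionale Darstellungen, J. Algebra 123 (1989).

\bibitem{Liu} Z. Liu, Local structure of finite morphisms from smooth varieties, arXiv:2612.27890.

\bibitem{MFK} D. Mumford, J. Fogarty, F. Kirwan, Geometric Invariant Theory, 3rd ed., Springer, 1994.

\bibitem{N1} H. Nakajima, Equidimensional actions of algebraic tori, Ann. Inst. Fourier 45 (1995).

\bibitem{N2} H. Nakajima, Reduced class groups grafting relative invariants, Adv. Math. 227 (2011).

\bibitem{NNS} F. Neumann, M. D. Neusel, L. Smith, Rings of generalized and stable invariants of pseudoreflections and pseudoreflection groups, J. Algebra 182 (1996).

\bibitem{Po} V. L. Popov, Representations with a free module of covariants, Funct. Anal. Appl. 10 (1976).

\bibitem{Ri} R. W. Richardson, Affine coset spaces of reductive algebraic groups, Bull. London Math. Soc. 9 (1977).

\bibitem{Sch} G. W. Schwarz, Representations of simple Lie groups with a free module of covariants, Invent. Math. 50 (1978).

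\bibitem{Se} J.-P. Serre, Groupes finis d'automorphismes d'anneaux locaux r\'eguliers, Colloque d'Alg\`ebre (Paris, 1967), Exp. 8, 1968.

\bibitem{Ses} C. S. Seshadri, Geometric reductivity over arbitrary base, Adv. Math. 26 (1977).

\bibitem{To} H. Toda, Cohomology mod 3 of the classifying space $BF_4$ of the exceptional group $F_4$, J. Math. Kyoto Univ. 13 (1973).

\bibitem{TvdK} A. Touz\'e, W. van der Kallen, Bifunctor cohomology and cohomological finite generation for reductive groups, Duke Math. J. 151 (2010).

\bibitem{W} D. L. Wehlau, A proof of the Popov conjecture for tori, Proc. Amer. Math. Soc. 114 (1992).

\bibitem{Xu} Z. Xu, Finite covers and quotient singularities, arXiv:2612.24504.

\end{thebibliography}

\end{document}
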